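\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\0}{\Omega}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[The lubrication limit of three-dimensional Darcy flow]{The global lubrication limit of three-dimensional Darcy flow with moving contact lines}
\author{Claude}
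\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K65, 35Q35, 35R35, 49Q20, 76A20, 76D27}
\keywords{Thin Film equation; Muskat problem; lubrication approximation; complete wetting; minimizing movements}

\begin{document}

\begin{abstract}
We prove that three-dimensional Darcy flows driven by capillarity on a completely wetting substrate converge, in the limit of small thickness and globally in time, to non-negative entropy solutions of the Thin Film equation with zero contact angle. Dry regions, overhangs and changes of topology are allowed. The result covers the minimizing movements of the problem, so that the existence of smooth solutions need not be assumed.
\end{abstract}

\maketitle

\section{Introduction and the main result}\label{S:1}

This paper is concerned with the one-phase Muskat problem
\begin{equation}\label{eq:D}
\left\{
\begin{array}{rcll}
\Delta p&=&0&\text{in $E(t)$},\\
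\p_yp&=&0&\text{on the wetted part of $W$},\\
p&=&H&\text{on $\Sigma(t)\setminus W$},\\
\e V&=&-\p_\nu p&\text{on $\Sigma(t)\setminus W$},
\end{array}
\right.
\end{equation}
which describes a liquid moving in a porous medium under the action of surface tension. We set $\T:=\R^2/\mathbb Z^2$, write $z=(x,y)$ for the points of $\T\times\R$, and denote the vertical unit vector by $e$. The liquid has pressure $p$ and occupies a bounded set $E(t)$ above the impermeable substrate $W:=\T\times\{0\}$. The surface $\Sigma(t)$ is the boundary of $\0(t):=E(t)\cup\{y\le0\}$, so it consists of the free surface and of the dry part of the substrate. Its outer normal is $\nu$, its normal velocity is $V$, and $H$ is the sum of its principal curvatures, positive for balls. The volume of the liquid is of order $\e\in(0,1]$, and the factor $\e$ in the last equation fixes the time scale. We prescribe $E(0)$ and impose complete wetting: the free surface meets $W$ tangentially.

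If $E(t)=\{0<y<\e u(t,x)\}$, a formal expansion in $\e$ leads to the Thin Film equation
\begin{equation}\label{eq:TFE}
\p_tu+\dv(u\nabla\Delta u)=0,\qquad (t,x)\in(0,\infty)\times\T .
\end{equation}
The same expansion produces the two-layer system derived in \cite{EMM} and studied in \cite{M}, which reduces to the one-dimensional version of \eqref{eq:TFE} when one layer is absent. Non-negative global weak solutions of these models have been constructed in \cite{BF,BBD,BP,DGG,MMS,M}. Much less is known on whether such solutions describe the flow from which the models were obtained. For strictly positive films the limit is justified in \cite{MP,BG} for planar Darcy flow and in \cite{GP} for Stokes flow. Kn\"upfer and Masmoudi \cite{KM} treat planar flows close to a wedge with non-zero contact angle. The result closest to ours is due to Giacomelli and Otto \cite{GO2}. They show that smooth planar solutions of \eqref{eq:D}, whose existence is presupposed, converge to weak solutions with zero contact angle; a time-discrete version is given in \cite{GO1}. To our knowledge, the limit has not been justified for a three-dimensional flow with contact lines.

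Two functionals will be used, the excess area and the potential energy
\[
\A_\e(E):=\frac{\Per(E\cup\{y\le0\})-1}{\e^2},\qquad \Y_\e(E):=\frac1{\e^2}\int_E y\,dz .
\]
Their formal limits are $\frac12\|\nabla u\|_2^2$ and $\frac12\|u\|_2^2$, and along \eqref{eq:D} they decrease at the rates
\[
\D_\e:=\frac1{\e^3}\int_E|\nabla p|^2\,dz,\qquad \I_\e:=\frac1{\e^3}\int_E\p_yp\,dz .
\]
Since there is no gravity in \eqref{eq:D}, the sign of $\I_\e$ is not evident. For smooth graphs over a fluid of infinite depth, Alazard and Bresch \cite{AB} proved that the corresponding rate is non-negative and controls the Hessian of a harmonic function. In three dimensions the substrate adds a cubic term of indefinite sign to their identity. We absorb this term by means of an explicit null Lagrangian, and obtain a coercive lower bound for $\I_\e$ which holds for liquid regions of any shape and is sharp in the limit $\e\to0$.

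The coercivity shows that no air is left below the limiting graph, which allows us to identify the pressure. The sharpness yields the contact angle. The reason is seen in one dimension, where a solution with slopes $s_i$ at its contact points satisfies
\[
\frac{d}{dt}\frac12\int u^2\,dx=-\int u|\p_x^2u|^2\,dx+\frac13\sum_i|s_i|^3 .
\]
The inequality inherited from \eqref{eq:D} leaves no room for the last sum. We give no rate of convergence, and the corresponding limit for two layers remains open.

We now specify the flows to which our result applies. A pair $(E,p)$ is called a \emph{state} if $E=\0\cap\{y>0\}$, the function $p$ is Lipschitz continuous on $\T\times\R$, and:
\begin{itemize}
\item[(S1)] $\0$ is open, contains $\{y<0\}$, is bounded from above, and lies on one side of a compact embedded surface $\Sigma=\p\0$ of class $W^2_q$ for all $q<\infty$;
\item[(S2)] $H\ge p$ a.e. on $\Sigma$, with equality a.e. on $\Sigma\setminus W$;
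\item[(S3)] $\int_E\nabla p\cdot\nabla\varphi\,dz\le0$ for all Lipschitz functions $\varphi\geq0$ vanishing outside $\0$.
\end{itemize}
The set $E$ may be disconnected, $\Sigma$ need not be a graph, and no bound on the norms in (S1) is required. With $E_x:=\{y:(x,y)\in E\}$, the rescaled thickness and flux are
\[
u^\e(x):=\frac{|E_x|}{\e},\qquad j^\e(x):=-\frac1{\e^2}\int_{E_x}\nabla_xp\,dy .
\]
A \emph{Darcy evolution} on $[0,T_*)$ with time step $\tau\ge0$ consists of a bounded set $E(0)$ of finite perimeter and a measurable family of states $(E(t),p(t))$, $0<t<T_*$, such that
\begin{gather}
\A_\e(E(t))+\frac12\int_0^t\D_\e\,ds\le\A_\e(E(0)),\qquad
\Y_\e(E(t))+\int_0^t\I_\e\,ds\le\Y_\e(E(0)),\label{eq:E1}\\
\Big|\int_\T(u^\e(t)-u^\e(0))\psi\,dx-\int_0^t\!\!\int_\T j^\e\cdot\nabla\psi\,dxds\Big|\le\tau\A_\e(E(0))\|D^2\psi\|_\infty\label{eq:E2}
\end{gather}
for all $\psi\in C^2(\T)$. If $\tau=0$, these relations are required for all $t$. If $\tau>0$, the family is constant on the intervals $((k-1)\tau,k\tau]$, and they are required for $t\in\tau\N$.

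Classical solutions of \eqref{eq:D} are Darcy evolutions with $\tau=0$. Here one extends $p$ so that $p\le0$ on the dry set, which is possible because $H\le0$ along a tangential contact line. For all $\e,\tau>0$, Otto's minimizing movement scheme \cite{O} provides a Darcy evolution on $[0,\infty)$, see Proposition \ref{P:1}.

We set $Q_T:=(0,T)\times\T$, $Q_T^+:=Q_T\cap\{u>0\}$, and $\Phi(s):=s\ln s-s+1$. Our main result reads as follows.

\begin{thm}\label{T:1}
Let $u_0\in H^1(\T)$ be non-negative and $T_*\in(0,\infty]$. For a sequence $\e\to0$, consider Darcy evolutions on $[0,T_*)$ with arbitrary time steps $0\le\tau(\e)\to0$ such that
\begin{equation}\label{eq:ID}
u^\e(0)\to u_0\ \text{ in }L_1,\quad \A_\e(E(0))\to\tfrac12\|\nabla u_0\|_2^2,\quad \Y_\e(E(0))\to\tfrac12\|u_0\|_2^2 .
\end{equation}
Then there are a subsequence and a function $u\ge0$ with $u(0)=u_0$ such that, for all $T<T_*$:
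\begin{itemize}
\item[$(1)$] $u^\e(t)\to u(t)$ in $L_1$, and the sets $\{(x,y):(x,\e y)\in E(t)\}$ converge in measure to $\{0<y<u(t,x)\}$, uniformly for $t\in(0,T]$;
\item[$(2)$] $u\in L_\infty(0,T;H^1)\cap L_2(0,T;H^2)\cap C([0,T],L_2)$, the function $u(t)$ belongs to $H^3_{\rm loc}(\{u(t)>0\})$ for almost all $t$, and $j^\e\to{\bf 1}_{\{u>0\}}u\nabla\Delta u$ in the sense of distributions on $Q_T$;
\item[$(3)$] for all $\psi\in C^2(\T)$,
\[
\int_\T u(T)\psi\,dx-\int_\T u_0\psi\,dx+\int_{Q_T}\Delta u\,(\nabla u\cdot\nabla\psi+u\Delta\psi)\,dxdt=0 .
\]
\end{itemize}
Moreover, the limit satisfies the entropy and energy inequalities
\begin{align*}
&(4)\quad\int_\T\Phi(u(T))\,dx+\int_{Q_T}|\Delta u|^2\,dxdt\le\int_\T\Phi(u_0)\,dx,\\
&(5)\quad\frac12\|\nabla u(T)\|_2^2+\frac12\int_{Q_T^+}u|\nabla\Delta u|^2\,dxdt\le\frac12\|\nabla u_0\|_2^2 .
\end{align*}
\end{thm}

The sets $\{0<y<\min\{\e u_0,1\}\}$ satisfy \eqref{eq:ID}. As usual, the regularity $u(t)\in H^2$ is the weak form of the zero contact angle condition. The factor $1/2$ in front of the dissipation in $(5)$ comes from the time discretization. It can be dropped whenever it can be dropped in \eqref{eq:E1}, as for classical solutions. Planar flows are included as evolutions independent of $x_2$.

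For fixed $\e$, the minimizing movements converge along a sequence $\tau\to0$, in measure and locally uniformly in time, to a so-called \emph{flat flow}, see \cite{O,CL}. In the related settings of \cite{CL,JKM}, such limits are identified as distributional solutions under the hypothesis that the perimeters converge. We need no hypothesis of this kind.

\begin{cor}\label{C:1}
\begin{itemize}
\item[$(i)$] Any sequence of flat flows whose initial sets satisfy \eqref{eq:ID} has a subsequence which converges, as in Theorem \ref{T:1} $(1)$, to a global solution of \eqref{eq:TFE} with the properties $(3)$--$(5)$.
\item[$(ii)$] If \eqref{eq:TFE} has a smooth positive solution $v$ on $[0,T]$ with $v(0)=u_0$, then $u=v$ on $[0,T]$. In particular, the whole sequence converges on this interval.
\end{itemize}
\end{cor}

In Section \ref{S:2} we show that the minimizing movements are Darcy evolutions. Section \ref{S:3} is the core of the paper: there we prove the lower bound for $\I_\e$ and pass to the limit at a fixed time. In Section \ref{S:4} we integrate in time, recover the contact angle, and prove Theorem \ref{T:1} and Corollary \ref{C:1}.

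\section{The time-discrete problem}\label{S:2}

Let $\e,\tau>0$ and let $E^0\subset\T\times(0,\infty)$ be a bounded set of finite perimeter and positive volume. Given $E^{k-1}$, we choose $E^k$ as a minimizer of
\begin{equation}\label{eq:JKO}
\Per(E\cup\{y\le0\})+\frac{\e}{2\tau}W_2^2(E,E^{k-1})
\end{equation}
among the sets $E\subset\T\times(0,\infty)$ with $|E|=|E^0|$. Here $W_2$ is the quadratic Wasserstein distance between the restrictions of the Lebesgue measure to the two sets.

\begin{prop}\label{P:1}
Minimizers of \eqref{eq:JKO} exist. For every choice of them there are functions $p^k$ such that $E(0):=E^0$ and $(E(t),p(t)):=(E^k,p^k)$, $t\in((k-1)\tau,k\tau]$, define a Darcy evolution on $[0,\infty)$.
\end{prop}

The arguments are of a standard type, cf. \cite{O,CL,Mg}. We include them because the substrate acts as an obstacle. We write $E_-:=E^{k-1}$ and assume inductively that this set is bounded.

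\subsection{Existence and regularity of the minimizers}
Along a minimizing sequence the perimeters and the second moments are bounded, so that a minimizer $E$ exists. We compare it with other sets by means of two facts. First, inside any ball of $\{y>0\}$ which meets the reduced boundary of $E$, the volume can be changed by any small amount $s$ so that the perimeter and the set change by $O(|s|)$, cf. \cite[Lemmas 17.9 and 17.21]{Mg}. Second, if $|E'|=|E|$ and both $E'\setminus E$ and $E_-$ lie in $\{y\le R\}$, then
\[
W_2^2(E',E_-)\le W_2^2(E,E_-)+C_R|E'\setminus E|,
\]
as one sees by keeping the optimal plan on $E\cap E'$.

Let $\mu(r):=|E\cap\{y>r\}|$. Removing $E\cap\{y>r\}$ and restoring the volume, we get $\Per(E\cap\{y>r\})\le-2\mu'(r)+C\mu(r)$ for almost all large $r$. The isoperimetric inequality gives $-\mu'\ge c\mu^{2/3}$ for large $r$. Hence $E$ is bounded.

Next, let $F$ differ from $\0=E\cup\{y\le0\}$ only inside a small ball. Replacing $F$ by $F\cup\{y\le0\}$ does not increase its perimeter. Restoring the volume in another ball, we find $\Per(\0)\le\Per(F)+\Lambda|F\triangle\0|$ for some constant $\Lambda$. In three dimensions, a set with this property has an open representative whose boundary is of class $C^{1,\alpha}$, cf. \cite[Theorems 21.8 and 28.1]{Mg}. Its mean curvature is bounded by $\Lambda$, and elliptic regularity yields (S1).

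\subsection{The pressure}
Let $S:=\T\times[0,R]$, where $E\cup E_-\subset\{y<R-1\}$. By Kantorovich duality, $\frac12W_2^2(E,E_-)$ is the maximum of the concave functional
\[
\phi\mapsto\int_E\phi\,dz+\int_{E_-}\min_{z\in S}\big(\tfrac12{\rm dist}^2(z,z')-\phi(z)\big)\,dz'
\]
over the functions on $S$ which vanish at a fixed point and have Lipschitz constant at most ${\rm diam}\,S$. The set $\mathcal P$ of maximizers is convex and compact in $C(S)$.

Call a smooth vector field $X$ admissible if it is supported in $\{|y|<R\}$ and $X\cdot e\ge0$ on $W$. Fix an admissible $X_0$ supported in $\{y>0\}$ with $\int_\Sigma X_0\cdot\nu=1$. Let $X$ be admissible with $\int_\Sigma X\cdot\nu=0$. Moving $\0$ along $X$ for a time $s>0$, and then along $X_0$ for a time $O(s^2)$, we obtain competitors $E_s$. If $\phi_s$ is a maximizer for the pair $(E_s,E_-)$, then
\[
\tfrac12W_2^2(E_s,E_-)-\tfrac12W_2^2(E,E_-)\le\int({\bf 1}_{E_s}-{\bf 1}_E)\phi_s\,dz .
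\]
A subsequence of $(\phi_s)$ converges uniformly to an element of $\mathcal P$ as $s\to0$. The minimality of $E$ therefore gives
\[
\max_{\phi\in\mathcal P}\int_\Sigma\Big(H+\frac\e\tau\phi\Big)X\cdot\nu\ge0 .
\]
These fields $X$ form a convex cone. By the minimax theorem, a single $\phi\in\mathcal P$ makes the integral non-negative for all of them. We set
\[
p:=\int_\Sigma\Big(H+\frac\e\tau\phi\Big)X_0\cdot\nu-\frac\e\tau\phi
\]
and extend $p$ to a Lipschitz function on $\T\times\R$. Then $\int_\Sigma(H-p)X\cdot\nu\ge0$ for all admissible $X$, which is (S2).

\subsection{Proof of Proposition \ref{P:1}}
The optimal map from $E$ to $E_-$ is $\Theta_1$, where $\Theta_s(z):=z+s(\tau/\e)\nabla p(z)$. For $s\in[0,1]$, the map $\Theta_s$ pushes ${\bf 1}_E$ forward to a density which is bounded by $1$ and supported in $\{y\ge0\}$, cf. \cite{Mc,CMS}. If $\varphi$ is as in (S3), it follows that $\int_E\varphi\circ\Theta_s\le\int_E\varphi$. Differentiating at $s=0$, as in \cite{MRS}, we obtain (S3).

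Since $W_2^2(E,E_-)=(\tau/\e)^2\int_E|\nabla p|^2$, comparison with $E_-$ gives $\A_\e(E)+\tau\D_\e/2\le\A_\e(E_-)$. Applying the identity $\int_{E_-}f=\int_Ef\circ\Theta_1$ to $f=y$, we get $\Y_\e(E)+\tau\I_\e=\Y_\e(E_-)$. For $f=\psi(x)$, it gives
\[
\Big|\frac1\e\int_E\psi-\frac1\e\int_{E_-}\psi-\tau\int_\T j^\e\cdot\nabla\psi\Big|\le\frac{\tau^2}2\D_\e\|D^2\psi\|_\infty .
\]
Summation over $k$ yields \eqref{eq:E1} and \eqref{eq:E2}, because $\A_\e\geq0$. \qed

\section{Thin states with bounded dissipation}\label{S:3}

We first record what the area controls. Given a state, let $\Gamma$ be the set of those $x\in\T$ for which the vertical line through $x$ meets $\Sigma$ exactly once. Every vertical line meets $\Sigma$, and $\int_\Sigma f(x)\nu_3=\int_\T f$ for continuous $f$. Together with the area formula, this shows that
\begin{equation}\label{eq:A1}
\int_\Sigma(1-\nu_3)=\e^2\A_\e(E),\qquad|\T\setminus\Gamma|\le\e^2\A_\e(E).
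\end{equation}
For $\xi\in C^1(\T,\R^2)$ with $\e|\xi|\le1$, we integrate $\nu\cdot(\e\xi,\sqrt{1-\e^2|\xi|^2})\le1$ over $\Sigma$ and find
\begin{equation}\label{eq:A2}
\int_\T u^\e\dv\xi\,dx\le\A_\e(E)+\frac1{\e^2}\int_\T\Big(1-\sqrt{1-\e^2|\xi|^2}\Big)\,dx .
\end{equation}
Thus the total variation of $u^\e$ is at most $\A_\e(E)+1$, and every $L_1$-limit $u$ satisfies $\frac12\|\nabla u\|_2^2\le\liminf\A_\e(E)$.

A function $u\ge0$ will be called \emph{regular} if it belongs to $H^1\cap C(\T)\cap H^3_{\rm loc}(\{u>0\})$. For such $u$ we set $j(u):={\bf 1}_{\{u>0\}}u\nabla\Delta u$ and
\[
\D(u):=\int_{\{u>0\}}u|\nabla\Delta u|^2\,dx,\qquad\I(u):=\int_{\{u>0\}}u\,q(D^2u)\,dx,
\]
where, for symmetric $2\times2$ matrices $N$,
\[
q(N):=\frac{2|N|^2+(\tr N)^2}3=|N|^2+\frac23\det N .
\]

\begin{prop}\label{P:2}
Every state satisfies $\I_\e\ge0$. Let $K\ge1$, and consider states, indexed by a sequence $\e\to0$, for which $\A_\e(E)$ is bounded, $\D_\e+\I_\e\le K$, and $u^\e\to u$ in $L_1$. Then:
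\begin{itemize}
\item[$(i)$] $u$ is regular and $\|u\|_\infty\le C\sqrt K$, where $C$ depends only on $\|u\|_1$;
\item[$(ii)$] $\I(u)\le\liminf\I_\e$ and $\D(u)\le\liminf\D_\e$;
\item[$(iii)$] $\int_\T j^\e\cdot\xi\,dx\to\int_\T j(u)\cdot\xi\,dx$ for all $\xi\in C(\T,\R^2)$.
\end{itemize}
\end{prop}

The proof uses an auxiliary harmonic function, namely the pressure that gravity would induce in the liquid. We first bound its Hessian by $\I_\e$, and then show that it converges uniformly.

\subsection{The dissipation of the potential energy}
A \emph{film} is a bounded open set $O\subset\T\times(0,\infty)$ whose boundary is the disjoint union of $W$ and of a surface $\Sigma$ as in (S1). Let $P\in W^2_q(O)\subset C^1(\ov O)$, $q>3$, be the solution of
\begin{equation}\label{eq:P}
\Delta P=0\ \text{ in }O,\qquad P=0\ \text{ on }\Sigma,\qquad\p_yP=-1\ \text{ on }W,
\end{equation}
and put
\[
g:=|\nabla P|,\qquad I(O):=-\int_\Sigma Hg .
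\]
We have $P\ge0$ and $\p_\nu P=-g$ on $\Sigma$. Moreover $\int_Og^2=\int_WP=-\int_O\p_yP$, whence
\begin{equation}\label{eq:g}
\int_Og^2\,dz\le|O|,\qquad\int_Og\,dz\le|O| .
\end{equation}
The function $P$ vanishes on the components of $O$ which are not adjacent to $W$. On the remaining component, $g>0$ almost everywhere. Integrands containing $1/g$ are set equal to zero where $g=0$.

\begin{lemma}\label{L:1}
There are a constant $c_0>0$ and quadratic forms $\q(\xi,\cdot)$ on the trace-free symmetric $3\times3$ matrices, depending continuously on $\xi\in\R^3\setminus\{0\}$, such that
\begin{equation}\label{eq:q}
\q(\xi,N)\ge c_0\frac{|N|^2}{|\xi|},\qquad\q(-e,N)\ge q(N'),
\end{equation}
where $N'$ is the horizontal $2\times2$ block of $N$, and such that every film satisfies
\begin{equation}\label{eq:key}
\int_{\{g>0\}}\q(\nabla P,D^2P)\,dz\le I(O).
\end{equation}
\end{lemma}

\begin{proof}
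Assume first that $\Sigma$ is smooth. We may discard the components on which $P=0$. Then $g>0$ on $\p O$ by Hopf's lemma. Let $n:=\nabla P/g$ and $U:=P|_W$.

We begin with the Bochner identity, as in \cite{AB}. On $\Sigma$ we have $n=-\nu$, so $\dv(gn)=0$ gives $\p_\nu g=-Hg$. On $W$ we have $\nabla_x\p_yP=0$ and $\p_y^2P=-\Delta U$, so $\p_yg=\Delta U/g$. For $g_\eta:=(g^2+\eta^2)^{1/2}$ one computes
\[
\Delta g_\eta\ge\frac{|D^2P|^2-|D^2P\,n|^2}{g_\eta}=\frac{g^2|\nabla n|^2}{g_\eta}.
\]
Integrating over $O$ and letting $\eta\to0$, we obtain
\begin{equation}\label{eq:B}
\int_Og|\nabla n|^2\,dz+\int_W\frac{\Delta U}g\,dx\le I(O).
\end{equation}

To write the second term as an integral over $O$, we define
\[
k(g):=-\int_0^1\frac{r^2g^2}{(1-r^2+r^2g^2)^{3/2}}\,dr,\qquad g>0 .
\]
This function satisfies
\begin{equation}\label{eq:k}
k(1)=-\frac13,\qquad|k(g)|\le g,\qquad|k|\le\kappa:=\frac{\pi}{3\sqrt3},\qquad g|k'|\le2|k| .
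\end{equation}
Indeed, let $a_1:=1-r^2$ and $a_2:=r^2g^2$. The second assertion follows from $\int_0^1(a_1+a_2)^{-3/2}dr=1/g$, and the third from $(a_1+a_2)^{3/2}\ge\frac{3\sqrt3}2a_2\sqrt{a_1}$. The last one holds because $g\p_g$ multiplies the integrand by $2-3a_2/(a_1+a_2)\in[-1,2]$.

With $P_i:=\p_{x_i}P$, consider the vector field
\[
Z:=k(g)\,(n_1\nabla n_2-n_2\nabla n_1)\times\nabla P=\frac{k(g)}{g^2}(P_1\nabla P_2-P_2\nabla P_1)\times\nabla P .
\]
By \eqref{eq:k}, it extends by zero across $\{g=0\}$ to a Lipschitz field on $\ov O$. It is tangent to $\Sigma$. On $W$, where $g^2=1+\sigma^2$ with $\sigma:=|\nabla U|$, we have
\[
Z\cdot e=-\frac{k}{g^2}\big(\sigma^2\Delta U-\nabla U\cdot D^2U\,\nabla U\big).
\]
Let $\beta:=\int_0^1(1+r^2\sigma^2)^{-1/2}dr$. Integration by parts in $r$ gives $\beta=1/g-k\sigma^2/g^2$, and differentiation gives $\nabla\beta=(k/g^2)D^2U\,\nabla U$. Hence $\dv(\beta\nabla U)=\Delta U/g+Z\cdot e$ on $W$, and
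\[
\int_W\frac{\Delta U}g\,dx=-\int_WZ\cdot e\,dx=\int_O\dv Z\,dz .
\]
In view of \eqref{eq:B}, the inequality \eqref{eq:key} holds with the integrand
\begin{equation}\label{eq:qd}
\begin{aligned}
\q:={}&g|\nabla n|^2+\dv Z\\
={}&g|\nabla n|^2+2kg\,n\cdot(\nabla n_1\times\nabla n_2)+k'g\,n\cdot\big(\nabla g\times(n_1\nabla n_2-n_2\nabla n_1)\big).
\end{aligned}
\end{equation}
Since $\nabla g=Nn$ and $\nabla n=({\rm Id}-n\otimes n)N/g$ for $N=D^2P$, this is a quadratic form in $N$ whose coefficients are continuous functions of $\nabla P\neq0$.

To verify \eqref{eq:q}, let $(t_1,t_2,n)$ be a positively oriented orthonormal frame, and set $A_{ij}:=t_i\cdot Nt_j/g$ and $b_i:=t_i\cdot Nn/g$. Then $|\nabla n|^2=|A|^2+|b|^2$ and, as $N$ is trace-free,
\[
|N|^2=g^2\big(|A|^2+2|b|^2+(\tr A)^2\big)\le3g^2|\nabla n|^2 .
\]
Only derivatives along $t_1$ and $t_2$ enter the triple products in \eqref{eq:qd}. The first one equals $(\p_{t_1}n\times\p_{t_2}n)\cdot e=n_3\det A$, and the second one is bounded by $g|b||A|$. Using \eqref{eq:k} and $2|\det A|\le|A|^2$, we get
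\[
\q\ge g\big((1-\kappa)|A|^2-2\kappa|A||b|+|b|^2\big).
\]
The form on the right is positive definite, because $\kappa<0.61$ implies $\kappa^2<1-\kappa$. This proves the first inequality in \eqref{eq:q}. If $\nabla P=-e$, the last term of \eqref{eq:qd} vanishes and $\q=|N'|^2+|b|^2+\frac23\det N'$, which proves the second one.

Finally, a general $\Sigma$ is the limit in $W^2_q$ of smooth surfaces. The corresponding solutions of \eqref{eq:P} converge in $C^1$ up to the boundary, after straightening it, and locally in $C^2$. The mean curvatures converge in $L_q$. Since $\q\ge0$, Fatou's lemma gives \eqref{eq:key}.
\end{proof}

The next lemma links $I$ to the pressure of a state. Lifting the state by $\delta$ removes the cusps at the contact line.

\begin{lemma}\label{L:2}
If $(E,p)$ is a state, then the films $O_\delta:=(\0+\delta e)\cap\{y>0\}$ satisfy
\[
\limsup_{\delta\searrow0}I(O_\delta)\le\int_E\p_yp\,dz .
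\]
\end{lemma}

\begin{proof}
We translate back and work in $O:=\0\cap\{y>-\delta\}$. The function $w:=P+y$ is harmonic, $\p_yw=0$ on $\{y=-\delta\}$, and $\p_\nu w=\nu_3-g$ on $\Sigma$. As $w\ge0$ on $W$, the maximum principle gives $w\ge0$ in the slab $\{-\delta<y<0\}$. At the points of $\Sigma\cap W$ we have $w=0$ and $\nu=e$, so $\p_\nu w\le0$ there. Using $\int_\Sigma H\nu_3=0$ and (S2), we conclude that
\begin{align*}
I(O_\delta)&=\int_\Sigma H\p_\nu w\le\int_\Sigma p\,\p_\nu w=\int_O\nabla p\cdot\nabla w\\
&=\int_E\p_yp+\int_E\nabla p\cdot\nabla P+\int_{\{-\delta<y<0\}}\nabla p\cdot\nabla w .
\end{align*}
The second integral on the right is non-positive by (S3). The third one is $O(\sqrt\delta)$ by \eqref{eq:g} and the Lipschitz continuity of $p$.
\end{proof}

Lemmas \ref{L:1} and \ref{L:2} show that $\I_\e\ge0$.

\subsection{Uniform convergence of the auxiliary pressure}
We assume now the hypotheses of Proposition \ref{P:2} and take $\e$ small. For each $\e$ we choose $\delta\le\e^2$ such that the film $O:=O_\delta$ satisfies
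\begin{equation}\label{eq:O}
I(O)\le\e^3\I_\e+\e^4 .
\end{equation}
With constants $C$ depending only on $\|u\|_1$, we then have
\[
|O|\le C\e,\qquad J:=\int_O\frac{|D^2P|^2}g\,dz\le CK\e^3 .
\]
We extend $P$ by zero to $\{y\geq0\}$, then evenly in $y$, and set $\wt P(x,y):=P(x,\e y)/\e$.

\begin{lemma}\label{L:3}
The function $u$ is continuous, $\|u\|_\infty\le C\sqrt K$, and $\wt P\to(u(x)-y)_+$ locally uniformly in $\T\times[0,\infty)$.
\end{lemma}

\begin{proof}
Let $M:=\max P>0$. We estimate separately the horizontal gradient of $P$ and the part of the gradient which is large. The horizontal field $P|\nabla_xP|^2\nabla_xP/g$ has no flux through $\p O$. Integrating its divergence, we find $\int_O|\nabla_xP|^4/g\le CM\int_O|\nabla_xP|^2|D^2P|/g$, and thus
\begin{equation}\label{eq:L4}
\int_O\frac{|\nabla_xP|^4}g\,dz\le CM^2J .
\end{equation}
Next, let $m:=(\sqrt g-\sqrt2)_+$, so that $\int_O|\nabla m|^2\le J/4$. The field $Pm^2(\nabla P+e)$ has no flux through $\p O$ either. Where $m>0$, we have $g^2+\p_yP\ge g^2/2$ and $|\nabla P+e|\le3g/2$. Hence
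\[
\frac12\int_Og^2m^2\le\int_O(g^2+\p_yP)m^2=-2\int_OPm(\nabla P+e)\cdot\nabla m\le3M\int_Ogm|\nabla m|,
\]
which gives $\int_Og^2m^2\le9M^2J$. The function $F:=Pm$, extended in the same way as $P$, therefore belongs to $H^1(\T\times\R)$, and $\|\nabla F\|_2^2\le CM^2J$. It vanishes outside a set of measure $C\e$, so that $\|F\|_2\le C\e^{1/3}\|F\|_6$. The inequalities of Sobolev and Hardy now yield
\begin{equation}\label{eq:F}
\|F\|_6^2+\sup_z\int_{B_{1/4}(z)}\frac{F^2(z')}{|z'-z|^2}\,dz'\le CM^2J .
\end{equation}

Consider the Lipschitz function $G:=P^3$. Since $g\le4+2m^2$, and $g\le4m^2$ where $g>8$, we have
\[
|\nabla G|\le12M^2+6F^2,\qquad|\nabla_xG|\le3M^2|\nabla_xP|{\bf 1}_{\{g\le8\}}+12F^2 .
\]
For $\eta\in(0,1]$, let $G_\eta$ be the convolution of $G$ with a standard three-dimensional mollifier of radius $\eta\e$. By \eqref{eq:F},
\begin{equation}\label{eq:G1}
|G-G_\eta|(z)\le C\int_{B_{\eta\e}(z)}\frac{|\nabla G(z')|}{|z'-z|^2}\,dz'\le CM^2(\eta\e+K\e^3).
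\end{equation}
The mollification maps $L_r(\T\times\R)$ into $L_r$ of any horizontal plane with norm at most $C(\eta\e)^{-1/r}$. We use this with $r=4$ and \eqref{eq:L4}, and with $r=3$ and \eqref{eq:F}, to get
\begin{equation}\label{eq:G2}
\sup_y\|\nabla_xG_\eta(\cdot,y)\|_{L_3(\T)}\le C_\eta M^2\big(K^{1/4}(M\e)^{1/2}+K\e^{8/3}\big).
\end{equation}
Furthermore, $\int_\T P(x,y)\,dx\le\int_Og\le C\e$ for every $y$, so that $\int_\T G_1(x,y)\,dx\le CM^2\e$. Morrey's inequality on $\T$, together with \eqref{eq:G1} and \eqref{eq:G2} for $\eta=1$, gives
\[
M^3\le CM^2\big(\e+K^{1/4}(M\e)^{1/2}+K\e^{8/3}\big).
\]
Consequently $M\le C\sqrt K\e$ for small $\e$.

For fixed $\eta$, the functions $\e^{-3}G_\eta(x,\e y)$ are now uniformly bounded, uniformly H\"older continuous in $x$ by \eqref{eq:G2}, and uniformly Lipschitz continuous in $y$. By \eqref{eq:G1}, they differ from $\wt P^3$ by at most $CK(\eta+K\e^2)$. Hence the sequence $(\wt P)$ is relatively compact for locally uniform convergence.

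It remains to identify the limit. For $x\in\Gamma$, the section $O_x$ is the interval $(0,\e h)$, where $h:=u^\e(x)+\delta/\e$. Since $\p_yP(x,0)=-1$ and $P(x,\e h)=0$, we have for almost all $x\in\Gamma$ and all $y\ge0$
\[
|\wt P(x,y)-(h-y)_+|\le h\,\omega(x),\qquad\omega(x):=\int_{O_x}|\p_y^2P|\,dy .
\]
By \eqref{eq:g}, $\int_\T\omega\le(J|O|)^{1/2}\to0$, while $|\T\setminus\Gamma|\to0$ by \eqref{eq:A1}. Thus $\wt P\to(u-y)_+$ in measure, and all assertions follow.
\end{proof}

\subsection{Proof of Proposition \ref{P:2}}
Let $\K$ be a compact subset of $\{0\le y<u(x)\}$. Lemma \ref{L:3} implies that $\wt P>0$ on a fixed neighborhood of $\K$ for small $\e$. As $\delta\le\e^2$, we conclude that
\begin{equation}\label{eq:air}
\{(x,\e y):(x,y)\in\K\}\subset\0\qquad\text{for small $\e$}.
\end{equation}
For $(x_0,y_0)\in\K$, the function
\[
(x',y)\mapsto\e^{-1}P(x_0+\e x',\e y)+|y|-u(x_0)
\]
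is harmonic in a ball of fixed radius around $(0,y_0)$, by the boundary condition on $W$. It tends to zero uniformly, and so does its gradient at the center. Hence $\nabla P(x,\e y)\to-e$ uniformly on $\K$. From Lemma \ref{L:1} and \eqref{eq:O} we infer
\[
\I_\e+\e\ge(1-o(1))\int_\K q(D_x^2\wt P)\,dxdy .
\]
The form $q$ is positive definite and $\wt P\to u-y$ on $\K$. Exhausting $\{0\le y<u\}$ by such sets $\K$, we get $u\in H^2_{\rm loc}(\{u>0\})$ and $\I(u)\le\liminf\I_\e$.

We turn to the pressure. Let $\wt p(x,y):=p(x,\e y)/\e$ and $\wt E:=\{(x,y):(x,\e y)\in E\}$. Then
\begin{equation}\label{eq:Dp}
\D_\e=\int_{\wt E}|\nabla_x\wt p|^2+\e^{-2}|\p_y\wt p|^2\,dxdy,\qquad j^\e=-\int_{\wt E_x}\nabla_x\wt p\,dy .
\end{equation}
By \eqref{eq:air}, a subsequence of $\nabla_x\wt p$ converges weakly in $L_{2,\rm loc}(\{0\le y<u\})$ to a field $\varpi$. This field does not depend on $y$, because $\p_y\wt p\to0$.

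Let $B$ be a disc with $\ov B\subset\{u>0\}$, let $\zeta\in C_c^\infty(B)$, and fix $y_0\in(0,\min_{\ov B}u)$. Choose a smooth function $\chi$ with $\chi(0)=0$ and $\chi=1$ on $[y_0,\infty)$. By \eqref{eq:air}, the part of $\Sigma$ over $B$ lies above the height $\e y_0$. Hence (S2) gives
\[
\int_\Sigma H\zeta\nu_3=\int_E\p_y\big(p\,\zeta\,\chi(y/\e)\big)\,dz=\e\int_B\int_0^{y_0}\wt p\,\zeta\chi'\,dydx+O(\e^2),
\]
where we used $\int_E|\p_yp|\le(|E|\e^3K)^{1/2}$. On the other hand, by the first variation formula and \eqref{eq:A1},
\[
\int_\Sigma H\zeta\nu_3=-\int_\Sigma\nu_3\,\nu\cdot\nabla\zeta=-\int_\Sigma\nu\cdot\nabla\zeta+O(\e^2)=-\e\int_\T u^\e\Delta\zeta\,dx+O(\e^2).
\]
Therefore $\int_0^{y_0}\wt p\chi'\,dy\to-\Delta u$ in the sense of distributions on $B$, and $\varpi=-\nabla\Delta u$. In particular $u\in H^3_{\rm loc}(\{u>0\})$, and the whole sequence $\nabla_x\wt p$ converges. Since $u\in H^1$ by \eqref{eq:A2}, this completes the proof of $(i)$.

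The inequality $\D(u)\le\liminf\D_\e$ follows from \eqref{eq:Dp} by weak lower semicontinuity. Finally,
\[
\int_{\wt E\setminus\K}|\nabla_x\wt p|\,dxdy\le\sqrt K\,\big(\|u^\e\|_1-|\K|\big)^{1/2},
\]
and the limit of the right-hand side is arbitrarily small for large $\K$. This proves $(iii)$. \qed

\section{The proof of Theorem \ref{T:1}}\label{S:4}

We first pass to the limit in the continuity equation. The resulting solution is only known to solve \eqref{eq:TFE} on its positivity set. We then use the inequality for the potential energy to determine its behavior at the contact line.

By \eqref{eq:E2}, the mass $\|u^\e(t)\|_1$ is constant in time. By \eqref{eq:E1}, \eqref{eq:ID}, and $\I_\e\ge0$, the quantities $\A_\e(E(t))$ and $\int_0^t(\D_\e+\I_\e)\,ds$ are bounded by a constant $C$. Hence $u^\e(t)$ is bounded in $BV(\T)\hookrightarrow L_2$, cf. \eqref{eq:A2}, which also holds for the initial sets. Moreover $\|j^\e\|_1\le C\sqrt{\D_\e}$, so that
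\[
\Big|\int_\T(u^\e(t)-u^\e(s))\psi\,dx\Big|\le C\big((|t-s|+\tau)^{1/2}+\tau\big)\|\psi\|_{C^2}.
\]
By the Arzel\`a--Ascoli theorem, a subsequence converges in $L_1$, locally uniformly in time, to a function $u\in C([0,T_*),L_1)$ with $u(0)=u_0$. The limit is bounded in $H^1$, hence continuous in $L_2$. The set $\wt E(t)$ and the subgraph of $u^\e(t)$ differ by a set of measure at most $2\int_{\T\setminus\Gamma}u^\e\le C\e$. This proves $(1)$.

Fix $T<T_*$. By Fatou's lemma, $K(t):=2+\liminf(\D_\e+\I_\e)(t)$ is integrable on $(0,T)$. Proposition \ref{P:2}, applied to subsequences depending on $t$, shows for almost all $t$ that $u(t)$ is regular, that $\|u(t)\|_\infty\le C\sqrt{K(t)}$, and that
\[
\lambda\D(u(t))+(1-\lambda)\I(u(t))\le\liminf\big(\lambda\D_\e+(1-\lambda)\I_\e\big)(t),\qquad0<\lambda<1 .
\]
We integrate in time and let $\lambda\to1$, respectively $\lambda\to0$. Since $\Y_\e(E)\ge\frac12\|u^\e\|_2^2$, we obtain from \eqref{eq:E1} and \eqref{eq:ID} the estimate $(5)$, as well as
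\begin{equation}\label{eq:Y}
\frac12\|u(T)\|_2^2+\int_0^T\I(u)\,dt\le\frac12\|u_0\|_2^2 .
\end{equation}

Given $\xi\in C(\T,\R^2)$, let $r_\e(t):=\int_\T(j^\e(t)-j(u(t)))\cdot\xi\,dx$. This sequence is bounded in $L_2(0,T)$. For fixed $K_0$, Proposition \ref{P:2} $(iii)$ shows that $r_\e{\bf 1}_{\{\D_\e+\I_\e\le K_0\}}\to0$ almost everywhere, and the remaining times have measure at most $C/K_0$. Thus $r_\e\to0$ in $L_1(0,T)$. This gives the convergence of the fluxes in $(2)$ and, by \eqref{eq:E2},
\begin{equation}\label{eq:CE}
\p_tu+\dv j(u)=0 .
\end{equation}
As $\|j(u)\|_2^2\le\|u\|_\infty\D(u)\le CK^{3/2}$, we have $j(u)\in L_{4/3}(0,T;L_2)$, while $u\in L_\infty(0,T;H^1)$. Mollifying \eqref{eq:CE} in $x$, we therefore obtain
\begin{equation}\label{eq:chain}
\int_\T\Psi(u(T))\,dx-\int_\T\Psi(u_0)\,dx=\int_{Q_T}\Psi''(u)\,j(u)\cdot\nabla u\,dxdt
\end{equation}
for every $\Psi\in C^2([0,\infty))$ with bounded second derivative.

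The following lemma identifies the quantity which measures the contact angle. The integrations by parts in its proof are those used for entropy estimates in \cite{DGG}.

\begin{lemma}\label{L:4}
Let $u$ be regular with $\D(u)+\I(u)<\infty$. Then
\[
\mathcal R(u):=\I(u)+\int_\T j(u)\cdot\nabla u\,dx\ge0 .
\]
If $\mathcal R(u)=0$, then $u\in H^2$ and $\|D^2u\|_2^2\le C\D(u)^{2/3}$. In this case we also have, for $\eta>0$ and $\xi\in C^1(\T,\R^2)$,
\begin{align}
\int_\T\frac{j(u)\cdot\nabla u}{u+\eta}\,dx&\le-\int_\T\frac u{u+\eta}\,q(D^2u)\,dx,\label{eq:R1}\\
\int_\T j(u)\cdot\xi\,dx&=-\int_\T\Delta u\,\dv(u\xi)\,dx .\label{eq:R2}
\end{align}
\end{lemma}

\begin{proof}
All integrals in this proof are taken over $\{u>0\}$. Let $\varphi\in C^2([0,\infty))$ vanish near zero. Integrating by parts in two ways, we find
\begin{align*}
-\int\varphi(u)\nabla u\cdot\nabla\Delta u&=\int\varphi(u)|\Delta u|^2+\varphi'(u)|\nabla u|^2\Delta u\\
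&=\int\varphi(u)|D^2u|^2+\varphi'(u)\nabla u\cdot D^2u\,\nabla u .
\end{align*}
We add the first line to twice the second one and use $\int\dv(\varphi'(u)|\nabla u|^2\nabla u)=0$. This gives
\begin{equation}\label{eq:id}
-\int\varphi(u)\nabla u\cdot\nabla\Delta u=\int\varphi(u)q(D^2u)-\frac13\int\varphi''(u)|\nabla u|^4 .
\end{equation}
Let $\rho$ be a continuous probability density, supported in $[1/2,3]$ and positive on $[1,2]$. Define $\varphi_\delta$ by $\varphi_\delta(0)=\varphi_\delta'(0)=0$ and $\varphi_\delta''(s)=\rho(s/\delta)/\delta$. Then $0\le\varphi_\delta(s)\le s$ and $\varphi_\delta(s)\to s$ as $\delta\to0$. By \eqref{eq:id} and dominated convergence,
\[
\mathcal R(u)=\lim_{\delta\to0}\frac13\int\varphi_\delta''(u)|\nabla u|^4\ge0 .
\]

Assume now that $\mathcal R(u)=0$. Then
\begin{equation}\label{eq:zero}
\lim_{\delta\to0}\frac1\delta\int_{\{\delta\le u\le2\delta\}}|\nabla u|^4=0,
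\end{equation}
and in particular $\nabla u\in L_4$. Let $\varphi\in C^2([0,\infty))$ satisfy only $\varphi(0)=0$. Cutting $\varphi$ off between $\delta$ and $2\delta$ produces additional terms in $\varphi''$ which are supported in $[\delta,2\delta]$ and bounded by $C/\delta$. By \eqref{eq:zero}, the identity \eqref{eq:id} remains true for $\varphi$. For $\varphi(s)=s/(s+\eta)$ it reads
\[
-\int\frac{j(u)\cdot\nabla u}{u+\eta}=L:=\int\frac u{u+\eta}q(D^2u)+\frac23\int\frac{\eta|\nabla u|^4}{(u+\eta)^3}.
\]
This implies \eqref{eq:R1} on $\{u>0\}$. H\"older's inequality gives
\[
L\le\D(u)^{1/2}X^{1/4},\qquad X:=\int\frac{u^2|\nabla u|^4}{(u+\eta)^4}<\infty .
\]
The same cut-off shows that the divergence of $u^2(u+\eta)^{-3}|\nabla u|^2\nabla u$ has integral zero. Hence
\[
X=\int\frac{2\eta u|\nabla u|^4}{(u+\eta)^4}+\int\frac{u^2}{(u+\eta)^3}\big(|\nabla u|^2\Delta u+2\nabla u\cdot D^2u\,\nabla u\big)\le3L+C\sqrt{XL}.
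\]
It follows that $X\le CL$ and $L\le C\D(u)^{2/3}$, with $C$ independent of $\eta$. Letting $\eta\to0$, we obtain
\[
\int|D^2u|^2+\frac{|\nabla u|^4}{u^2}\le C\D(u)^{2/3}.
\]
Consequently $D^2\varphi_\delta(u)=\varphi_\delta'(u)D^2u+\varphi_\delta''(u)\nabla u\otimes\nabla u$ converges in $L_2(\T)$ to ${\bf 1}_{\{u>0\}}D^2u$. Thus $u\in H^2$, its Hessian vanishes almost everywhere on $\{u=0\}$, and $\varphi_\delta(u)\to u$ in $H^2$. Passing to the limit in $\int\varphi_\delta(u)\nabla\Delta u\cdot\xi=-\int\Delta u\dv(\varphi_\delta(u)\xi)$, we get \eqref{eq:R2}.
\end{proof}

We take $\Psi(s)=s^2/2$ in \eqref{eq:chain} and compare with \eqref{eq:Y}. The result is
\[
\int_0^T\mathcal R(u(t))\,dt\le0 .
\]
By Lemma \ref{L:4}, $\mathcal R(u(t))=0$ for almost all $t$. The lemma and $(5)$ now give $u\in L_2(0,T;H^2)$, which completes the proof of $(2)$. The identity $(3)$ follows from \eqref{eq:CE} and \eqref{eq:R2}. To obtain $(4)$, we take $\Psi(s)=\Phi(s+\eta)$ in \eqref{eq:chain}, use \eqref{eq:R1}, and let $\eta\to0$, noting that $\int_\T q(D^2u)=\int_\T|\Delta u|^2$ for $u\in H^2(\T)$. Theorem \ref{T:1} is proved. \qed

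\begin{proof}[Proof of Corollary \ref{C:1}]
Given a flat flow for each $\e$, we choose a time step $\tau(\e)\le\e$ for which the corresponding minimizing movement differs from the flat flow by a set of measure at most $\e^2$ at all times $t\le1/\e$. Then $(i)$ follows from Proposition \ref{P:1} and Theorem \ref{T:1}.

For $(ii)$, let $w:=u-v$ and $\mathcal H:=\int_\T u\ln(u/v)\,dx$. The functions $u$ and $v$ have the same mass, so $\|w\|_1^2\le C\mathcal H$ by Pinsker's inequality. The identity $(3)$ extends to smooth time-dependent test functions. With the test function $\ln v$ and the equation for $v$, it gives
\[
\frac d{dt}\int_\T u\ln v\,dx=-\int_\T\Delta v\big(\Delta u-\dv(u\nabla\ln v)\big)\,dx-\int_\T\Delta u\dv(u\nabla\ln v)\,dx .
\]
We subtract this from $(4)$ and use $\Delta u-\dv(u\nabla\ln v)=\Delta w-\dv(w\nabla\ln v)$ to get
\begin{align*}
\mathcal H(t)&\le-\int_{Q_t}\Delta w\big(\Delta w-\dv(w\nabla\ln v)\big)\,dxds\\
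&\le\int_0^t\Big(-\frac12\|\Delta w\|_2^2+C\|w\|_{H^1}^2\Big)\,ds\le C\int_0^t\|w\|_1^2\,ds\le C\int_0^t\mathcal H\,ds,
\end{align*}
where the third step follows by interpolation. Gronwall's lemma yields $u=v$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} T. Alazard and D. Bresch, \emph{Functional inequalities and strong Lyapunov functionals for free surface flows in fluid dynamics}, arXiv:2004.03440.

\bibitem{BBD} E. Beretta, M. Bertsch, and R. Dal Passo, \emph{Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation}, Arch. Rational Mech. Anal. 129 (1995), 175--200.

\bibitem{BF} F. Bernis and A. Friedman, \emph{Higher order nonlinear degenerate parabolic equations}, J. Differential Equations 83 (1990), 179--206.

\bibitem{BP} A. L. Bertozzi and M. Pugh, \emph{The lubrication approximation for thin viscous films: regularity and long-time behavior of weak solutions}, Comm. Pure Appl. Math. 49 (1996), 85--123.

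\bibitem{BG} E. Bocchi and F. Gancedo, \emph{Rigorous thin film approximations of the one-phase unstable Muskat problem}, arXiv:2201.06015.

\bibitem{CL} A. Chambolle and T. Laux, \emph{Mullins--Sekerka as the Wasserstein flow of the perimeter}, Proc. Amer. Math. Soc. 149 (2021), 2943--2956.

\bibitem{CMS} D. Cordero-Erausquin, R. J. McCann, and M. Schmuckenschl\"ager, \emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. 146 (2001), 219--257.

\bibitem{DGG} R. Dal Passo, H. Garcke, and G. Gr\"un, \emph{On a fourth-order degenerate parabolic equation: global entropy estimates, existence, and qualitative behavior of solutions}, SIAM J. Math. Anal. 29 (1998), 321--342.

\bibitem{EMM} J. Escher, A.-V. Matioc, and B.-V. Matioc, \emph{Modelling and analysis of the Muskat problem for thin fluid layers}, J. Math. Fluid Mech. 14 (2012), 267--277.

\bibitem{GO1} L. Giacomelli and F. Otto, \emph{Variational formulation for the lubrication approximation of the Hele-Shaw flow}, Calc. Var. Partial Differential Equations 13 (2001), 377--403.

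\bibitem{GO2} L. Giacomelli and F. Otto, \emph{Rigorous lubrication approximation}, Interfaces Free Bound. 5 (2003), 483--529.

\bibitem{GP} M. G\"unther and G. Prokert, \emph{A justification for the thin film approximation of Stokes flow with surface tension}, J. Differential Equations 245 (2008), 2802--2845.

\bibitem{JKM} M. Jacobs, I. Kim, and A. R. M\'esz\'aros, \emph{Weak solutions to the Muskat problem with surface tension via optimal transport}, Arch. Ration. Mech. Anal. 239 (2021), 389--430.

\bibitem{KM} H. Kn\"upfer and N. Masmoudi, \emph{Darcy's flow with prescribed contact angle: well-posedness and lubrication approximation}, Arch. Ration. Mech. Anal. 218 (2015), 589--646.

\bibitem{Mg} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{M} B.-V. Matioc, \emph{Non-negative global weak solutions for a degenerate parabolic system modelling thin films driven by capillarity}, Proc. Roy. Soc. Edinburgh Sect. A 142 (2012), 1071--1085.

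\bibitem{MP} B.-V. Matioc and G. Prokert, \emph{Hele-Shaw flow in thin threads: a rigorous limit result}, Interfaces Free Bound. 14 (2012), 205--230.

\bibitem{MMS} D. Matthes, R. J. McCann, and G. Savar\'e, \emph{A family of nonlinear fourth order equations of gradient flow type}, Comm. Partial Differential Equations 34 (2009), 1352--1397.

\bibitem{MRS} B. Maury, A. Roudneff-Chupin, and F. Santambrogio, \emph{A macroscopic crowd motion model of gradient flow type}, Math. Models Methods Appl. Sci. 20 (2010), 1787--1821.

\bibitem{Mc} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997), 153--179.

\bibitem{O} F. Otto, \emph{Dynamics of labyrinthine pattern formation in magnetic fluids: a mean-field theory}, Arch. Rational Mech. Anal. 141 (1998), 63--103.

\end{thebibliography}

\end{document}
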